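\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\puis}{\{\!\{q\}\!\}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cores}{cores}
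\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title[Deformations of rational varieties]{Unramified cohomology and deformations of rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that unramified cohomology of degree at least three, with any finite cyclic coefficients, is not a deformation invariant of rationally connected complex varieties. It can be zero on one fibre of a smooth projective family and, from degree six on, infinite on another. In particular, the integral Hodge conjecture in degree four can fail for arbitrarily small deformations of a rational variety. In our main examples the rational fibres form a countable dense set, and every other fibre violates this conjecture. We also give explicit families of sixfolds and of fourfolds.
\end{abstract}

\maketitle
\tableofcontents

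\section{Introduction}

In \cite{CTO89} Colliot-Th\'el\`ene and Ojanguren used the unramified cohomology groups $H^n_{\nr}(X,\Z/m)$ to prove that certain unirational varieties are not stably rational, extending the method of Artin and Mumford \cite{AM72} from $n=2$ to $n=3$. Colliot-Th\'el\`ene and Voisin later gave the third group a geometric meaning \cite[Th\'eor\`eme 1.1]{CTV12}. For a smooth projective rationally connected complex variety $X$, they proved that
\[
H^3_{\nr}(X,\Q/\Z)\cong Z^4(X),
\]
where $Z^{2i}(X)$ is the group of integral Hodge classes of degree $2i$ modulo algebraic classes.

The introduction of \cite{CTV12} points out that the behaviour of these groups in families is not understood. For arbitrary varieties they do vary, as Koll\'ar's hypersurfaces show (see \cite{Kol92,SV05}). For rationally connected varieties, where they serve as obstructions to rationality, the neighbouring invariants do not. Indeed, $H^1_{\nr}(X,\Z/m)$ vanishes, $H^2_{\nr}(X,\Z/m)\cong H^3(X,\Z)[m]$ is topological, and Voisin proved that $Z^{2\dim X-2}(X)$ is locally constant in families \cite[Proposition 1.3]{Voi13}. By recent work the last group is even zero (see \cite{TX26,IHC26}). This leaves the following problem, which to our knowledge has remained open: are $Z^4(X)$ and the groups $H^n_{\nr}(X,\Z/m)$, $n\geq3$, deformation invariants of rationally connected varieties? In particular, do they vanish on all deformations of a rational variety?

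Hassett, Pirutka and Tschinkel \cite{HPT18} showed that rationality itself is not deformation invariant, and Schreieder \cite{Sch19a} extended this to many types of quadric bundles. These results do not answer the question. The unramified class used there lives on the resolution of a singular degeneration, and it is not shown to exist on the smooth fibres. Our main result gives a negative answer in every degree $n\geq3$ and for every $m$.

\begin{thm}[= Theorem \ref{thm-main}]\label{thm-intro}
Let $m\geq2$ and let $Y$ be a smooth projective complex variety. There are a smooth projective family $\cX\to T$ of rationally connected varieties over a smooth connected curve and a countable subset $\Sigma\subset T(\C)$, dense in the Euclidean topology, such that:
\begin{itemize}
\item[(i)] $X_t$ is rational for every $t\in\Sigma$;
\item[(ii)] $H^3_{\nr}(X_t,\Z/m)\neq0$ for every $t\notin\Sigma$;
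\item[(iii)] for all but countably many $t$, there are injections
\[
H^j_{\nr}(Y,\Z/m)\hookrightarrow H^{j+3}_{\nr}(X_t,\Z/m)\qquad\text{for all }j\geq0.
\]
\end{itemize}
\end{thm}

Thus the unramified cohomology of any variety occurs, shifted by three, on deformations of a rational variety. The set $\Sigma$ is the locus where a given Brauer class on a product of two elliptic curves vanishes, so the rationality problem is decided for every fibre of the family.

\begin{cor}[= Corollary \ref{cor-main}]
Let $m\geq2$ and $N\geq3$. The family in Theorem \ref{thm-intro} can be chosen so that:
\begin{itemize}
\item[(i)] a fibre is rational if and only if it is stably rational, if and only if it satisfies the integral Hodge conjecture in degree four;
\item[(ii)] for very general $t$, the group $H^n_{\nr}(X_t,\Z/m)$ has an element of order $m$ for $3\leq n\leq N$, and is infinite for $6\leq n\leq N$.
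\end{itemize}
\end{cor}

The varieties of Theorem \ref{thm-intro} have large dimension. For $m=2$ there are much smaller examples. Put $p_t(b)\coloneqq b(b-1)(b-t^2)$ and $d\coloneqq p_2(a)p_t(b)$, and consider the affine hypersurfaces
\begin{align}
y_0^2-ay_1^2-by_2^2+aby_3^2&=1-d^2x^4,\label{equ-six}\\
y_0^2-ay_1^2&=1-d^2x^4\label{equ-four}
\end{align}
in the variables $a,b,x,y_i$, with parameter $t\in\C\setminus\{0,\pm1\}$.

\begin{thm}[= Theorem \ref{thm-small}]\label{thm-intro small}
The hypersurfaces \eqref{equ-six} and \eqref{equ-four} are birational to the fibres of two smooth projective families over $\A^1\setminus\{0,\pm1\}$, of unirational sixfolds and fourfolds respectively. The total space of each family carries an integral cohomology class $c$ of degree four with the following properties. The class $2c$ is algebraic. The restriction $c_t$ is algebraic for a Euclidean dense set of $t$, and it is not algebraic if $t$ is transcendental. Moreover, the sixfolds are rational for all $t$ in this dense set.
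\end{thm}

Four is the smallest dimension in which a non-algebraic class of this kind can exist, because the integral Hodge conjecture holds for uniruled threefolds \cite{Voi06}.

The proofs start from a Brauer class $\gamma_t$ on an abelian surface which vanishes on a dense set of parameters. Such classes are also the source of the rational fibres in \cite{Has99,HPT18}. Over the surface we build a fibration which is birationally trivial when $\gamma_t=0$, and which otherwise carries a nonzero unramified class $\gamma_t\cup(x)$. Its residues cancel as in \cite{AM72,CTO89}. To see that it is nonzero we evaluate it at a suitable point and degenerate, in the manner of Gabber \cite{Gab02} and Schreieder \cite{Sch19b}. Finally, a Weil restriction replaces the base by a rational variety without losing the class. All families are resolutions of finite quotients of smooth families, which is why they remain smooth at the special parameters.

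\subsection{Notations and Conventions}
\begin{itemize}
\item All fields contain $\overline\Q$. We fix $m\geq2$, write $M\coloneqq\Z/m$, and choose an isomorphism $M\cong\mu_m$ in order to drop Tate twists. Unspecified coefficients are $M$.
\item For $f\in F^*$ we write $(f)\in H^1(F)$ for the Kummer class, and $(f_1,\dots,f_n)$ for the cup product of such classes. We have $(f,1-f)=0$ and $(f,f)=0$.
\item Varieties are integral. A \emph{family} is a smooth projective morphism $\cX\to T$ with connected fibres $X_t$, where $T$ is a smooth connected complex curve. \emph{Very general} means outside a countable subset of $T(\C)$.
\item We write $\kappa\puis\coloneqq\bigcup_{r\geq1}\kappa((q^{1/r}))$ for the Puiseux series over a field $\kappa$.
\end{itemize}

\section{Unramified Cohomology}

In this section we collect the facts about unramified cohomology that we need, and we prove an injectivity statement for external products.

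\subsection{Residues and Evaluation}
A discrete valuation $\nu$ on a field $F$, with residue field $\kappa$ of characteristic zero, has a residue map $\partial_\nu\colon H^n(F)\to H^{n-1}(\kappa)$ which factors through the completion. If $\gamma$ comes from the valuation ring and has reduction $\bar\gamma$, then
\begin{equation}\label{equ-residue}
\partial_\nu(\gamma\cup(f))=\pm\nu(f)\bar\gamma .
\end{equation}
If $f$ is a unit, then $\partial_\nu(\gamma\cup(f))=\pm\partial_\nu(\gamma)\cup(\bar f)$ for every $\gamma$.

For a function field $F/k$, let $H^n_{\nr}(F/k)\subset H^n(F)$ be the common kernel of the residues at all discrete valuations trivial on $k$. These subgroups are preserved by restriction, corestriction and cup products. For a smooth variety $X$, let $\cH^n$ be the Zariski sheaf associated to $U\mapsto H^n(U)$, and put $H^n_{\nr}(X)\coloneqq H^0(X,\cH^n)$.

\begin{prop}[{\cite{BO74}, \cite{CTHK97}, \cite[\S4]{CT95}}]\label{prop-basic}
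Let $X$ be a smooth variety over a field $k$.
\begin{itemize}
\item[(a)] Let $R$ be the semilocal ring of finitely many points of an affine open subset of $X$. The map $H^n(R)\to H^n(k(X))$ is injective, and its image consists of the classes with zero residue at every prime of height one.
\item[(b)] If $X$ is projective, then $H^n_{\nr}(X)=H^n_{\nr}(k(X)/k)$. For $k=\bar k$ and $n>0$, this group vanishes if $X$ is stably rational.
\item[(c)] If $k\subset k'$ are algebraically closed, then $H^n(k(X))\to H^n(k'(X))$ is injective. If moreover $X$ is projective, then $H^n_{\nr}(X)\cong H^n_{\nr}(X_{k'})$.
\end{itemize}
\end{prop}

A class $\xi\in H^n_{\nr}(X)$ has a value $\xi(w)\in H^n(F)$ at every field-valued point $w\in X(F)$. By (a), all its values are zero if $\xi$ is zero in $H^n(k(X))$.

For $n=2$, the Kummer sequence and the injectivity of $\Br(X)\to\Br(k(X))$ show that a class in $H^2(X)$ vanishes in $H^2(k(X))$ if and only if it is the class of a divisor.

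\subsection{Relation with Cycle Class Maps}
We need the theorem of Colliot-Th\'el\`ene and Voisin in a form that applies to the total space of a family. Let $H^4_{\alg}(X)\subset H^4(X,\Z)$ be the subgroup of algebraic classes.

\begin{prop}[{\cite[\S3]{CTV12}}]\label{prop-CTV}
For smooth complex varieties $X$ there is a homomorphism
\[
\beta\colon H^3_{\nr}(X)\to H^4(X,\Z)/H^4_{\alg}(X)
\]
compatible with pull-backs. If $X$ is projective and rationally connected, then $\beta$ is an isomorphism onto $Z^4(X)[m]$.
\end{prop}

\begin{proof}
By \cite[Th\'eor\`eme 3.1]{CTV12}, the sheaves $\cH^n(\Z)$ are torsion free and $\cH^n(\Z)/m=\cH^n$. This gives an exact sequence
\[
0\to H^0(X,\cH^3(\Z))/m\to H^3_{\nr}(X)\to H^1(X,\cH^3(\Z))[m]\to0.
\]
The Bloch--Ogus spectral sequence gives an exact sequence
\[
0\to H^1(X,\cH^3(\Z))\to H^4(X,\Z)/H^4_{\alg}(X)\to H^0(X,\cH^4(\Z)),
\]
whose last term is torsion free. Both sequences are functorial, and together they define $\beta$. If $X$ is projective and rationally connected, then $H^0(X,\cH^3(\Z))=0$ by \cite[Proposition 3.3]{CTV12}, which gives the last assertion.
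\end{proof}

In higher degrees, unramified cohomology controls Bloch's higher cycle class map. For $X$ smooth projective and $n\geq3$, the long exact sequence of Kok and Zhou \cite[Theorem 1.1]{KZ24} contains the segment
\begin{equation}\label{equ-KZ}
H^n(X)\to H^n_{\nr}(X)\to\CH^{n-1}(X,n-3;M)\xrightarrow{\mathrm{cl}}H^{n+1}(X).
\end{equation}
For $n=3$ this is the sequence of Bloch and Ogus, and the third term is $\CH^2(X)/m$.

\subsection{External Products with Curves}
The argument of this subsection is a variant of Gabber's \cite{Gab02}; see also \cite{CT19}.

\begin{define}
Let $k\subset k'$ be algebraically closed subfields of $\C$, and let $C$ be a smooth projective curve over $k'$. A class $h\in H^1(C)$ is \emph{generic over $k$} if there is a $k$-embedding $k'(C)\hookrightarrow k(w)\puis$ which sends $h$ to $(w)$. Here $w$ is a variable.
\end{define}

\begin{lem}\label{lem-product}
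Suppose that $h$ is generic over $k$. For every $k$-variety $Z$, the map
\[
H^j(k(Z))\to H^{j+1}(k'(Z\times C)),\qquad u\mapsto u\cup h,
\]
is injective.
\end{lem}

\begin{proof}
Put $\kappa\coloneqq k(Z)(w)$. Elements of $k(Z)$ which are linearly independent over $k$ remain so over $k(w)$. By comparing coefficients, we see that $k(Z)\otimes_k k(w)\puis\to\kappa\puis$ is injective. The given embedding therefore extends to $k'(Z\times C)\hookrightarrow\kappa\puis$, and it sends $u\cup h$ to $u\cup(w)$. The map $H^*(\kappa)\to H^*(\kappa\puis)$ is injective, and $u\cup(w)\in H^{j+1}(\kappa)$ has residue $\pm u$ at $w=0$.
\end{proof}

For $s\in\C\setminus\{0,\pm1\}$, put
\[
f_s(x)\coloneqq(1-sx)(1-s/x),
\]
and let $C_s$ be the smooth projective model of the curve $z^m=f_s(x)$. Since $f_s$ has simple poles at $0$ and $\infty$, this cover of $\PP^1$ is connected and totally ramified over both points. The divisor of $x$ on $C_s$ is thus divisible by $m$, and $(x)$ extends to a class $h_s\in H^1(C_s)$.

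\begin{lem}\label{lem-generic}
Let $k\subset\C$ be algebraically closed.
\begin{itemize}
\item[(a)] If $s\notin k$ and $k'=\overline{k(s)}$, then $h_s$ is generic over $k$.
\item[(b)] If $E$ is an elliptic curve with $j(E)\notin k$ and $k'=\overline{k(j(E))}$, then every class $h\in H^1(E)$ of order $m$ is generic over $k$.
\end{itemize}
\end{lem}

\begin{proof}
The field $\Omega\coloneqq k\puis$ is algebraically closed. For (a), embed $k'$ in $\Omega$ by $s\mapsto q$. Then send $x$ to $w$, and send $z$ to an $m$-th root of $f_q(w)\in1+qk(w)[[q]]$.

For (b), let $E_q$ be the Tate curve over $k((q))$; see \cite[Chapter V]{Sil94}. The $m$-th power map on Tate parameters induces an isogeny $E_{q^{1/m}}\to E_q$. It is a $\mu_m$-torsor, whose class $h_q$ has order $m$. Choose a $k$-embedding $k'\hookrightarrow\Omega$ with $j(E)\mapsto j(E_q)$, so that $E_\Omega\cong(E_q)_\Omega$. The Galois group of $k'/k(j(E))$ acts on the $m$-torsion of a model of $E$ through all of $\SL_2(\Z/m)$; see \cite[Chapter 6]{Lan87}. It is therefore transitive on the classes of order $m$, and we may arrange that $h$ corresponds to $h_q$.

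The Tate parameter $w$ defines a point of $E_q$ over $k(w)\puis$. Its first coordinate is $w/(1-w)^2+O(q)$, which does not lie in $\Omega$. So this point gives an embedding of $k'(E)$. The fibre of the torsor over it consists of the points whose parameters are the $m$-th roots of $w$. As the Tate uniformization is Galois equivariant, $h$ is sent to $(w)$.
\end{proof}

\section{Weil Restriction in Families}

In this section we show how to pass from a fibration over an irrational base to a fibration over a rational base, keeping both the unramified classes and the smoothness of the family.

\subsection{Finite Quotients}
We use resolution of singularities in the form of \cite[Theorem 3.36]{Kol07}: there is a projective resolution which is an isomorphism over the smooth locus and commutes with smooth morphisms. In particular it is equivariant. Hence a smooth affine variety with an action of a finite group has an equivariant smooth projective compactification. The next consequence is standard.

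\begin{lem}\label{lem-quotient}
Let $\cW\to T$ be a family, and let a finite group $G$ act on $\cW$ over $T$. The functorial resolution $\cX$ of $\cW/G$ is a family over $T$, and $X_t\to W_t/G$ is birational for every $t$.
\end{lem}

\begin{proof}
The quotient is projective over $T$ with fibres $W_t/G$. Let $y\in W_t$ be a closed point with stabilizer $H$, and put $N\coloneqq T_yW_t$. As $H$ is linearly reductive, there are an $H$-stable affine neighbourhood $U\subset\cW$ of $y$ and an equivariant map $U\to N$ which sends $y$ to $0$ and induces the identity on $T_yW_t$. Then $U\to N\times T$ is \'etale at $y$. Taking invariants in the completed local rings, we see that the two maps
\[
\cW/G\longleftarrow U/H\longrightarrow(N/H)\times T
\]
are \'etale at the image of $y$. So $\cX\to\cW/G$ is, \'etale locally on the target, the product of $T$ with the resolution of $N/H$. Hence $\cX$ is smooth over $T$, and each $X_t$ is a resolution of $W_t/G$.
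\end{proof}

\subsection{Unramified Classes on Weil Restrictions}

\begin{prop}\label{prop-Weil}
Let $K/K_0$ be a finite extension of function fields over $\C$. Let $V$ be a smooth projective geometrically integral $K$-variety with a point $o\in V(K)$, and let $W\coloneqq R_{K/K_0}V$ be its Weil restriction.
\begin{itemize}
\item[(a)] If $V$ is rational over $K$, then $W$ is rational over $K_0$.
\item[(b)] There is an injective homomorphism
\[
\{\xi\in H^n_{\nr}(K(V)/\C)\mid\xi(o)=0\}\hookrightarrow H^n_{\nr}(K_0(W)/\C).
\]
\end{itemize}
\end{prop}

\begin{proof}
Weil restriction preserves affine spaces and nonempty open subsets, which gives (a).

The evaluation map $e\colon W_K\to V$ is geometrically the projection of a product onto a factor, so it is dominant. For $\xi$ as in (b), we put
\[
\rho(\xi)\coloneqq\cores_{K(W_K)/K_0(W)}(e^*\xi)\in H^n_{\nr}(K_0(W)/\C).
\]
We recover $\xi$ as a value of $\rho(\xi)$. Let $F\coloneqq K(V)$. Multiplication splits off a factor of the \'etale $F$-algebra $F\otimes_{K_0}K=F\times F'$. Then $W(F)=V(F)\times V(F')$. Let $w\in W(F)$ be the pair consisting of the generic point of $V$ and the point $o$.

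Let $R$ be the local ring of $W$ at the image of $w$. By Proposition \ref{prop-basic}(a), the class $e^*\xi$ comes from $H^n(R\otimes_{K_0}K)$. The trace map to $H^n(R)$ commutes with base change, both to $K_0(W)$ and to $F$. Therefore
\[
\rho(\xi)(w)=\xi+\cores_{F'/F}(\xi(o)_{F'})=\xi.\qedhere
\]
\end{proof}

\begin{prop}\label{prop-Weil family}
Let $Y$ be a smooth projective complex variety, $E$ an elliptic curve and $\cE\to T$ an elliptic scheme. Let
\[
p\colon\cV\to\cB\coloneqq Y\times E\times\cE
\]
be smooth and projective with connected fibres. There is a family $\cX\to T$ with the following property. For every $t$, the field $K\coloneqq\C(B_t)$ is finite over a purely transcendental extension $K_0$ of $\C$, and
\[
\C(X_t)\cong K_0(R_{K/K_0}V),
\]
where $V$ is the fibre of $p$ over the generic point of $B_t$.
\end{prop}

\begin{proof}
Choose a finite morphism $Y\to\PP^r$, where $r=\dim Y$. Let $\Gamma_Y$ be the group of the Galois closure of $\C(Y)/\C(\PP^r)$, and let $H\subset\Gamma_Y$ be the subgroup fixing $\C(Y)$. Normalizing $\PP^r$ in the Galois closure and resolving, we get a smooth projective $\Gamma_Y$-variety $Y'$ with an $H$-invariant map to $Y$.

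The group $\Gamma\coloneqq\Gamma_Y\times\{\pm1\}^2$ acts on $\cB'\coloneqq Y'\times E\times\cE$ over $T$, faithfully on each fibre. We have $\C(B'_t)^H=K$, and
\[
K_0\coloneqq\C(B'_t)^\Gamma=\C(\PP^r\times\PP^1\times\PP^1).
\]
Let $\pi\colon\cB'\to\cB$ be the projection, and form the fibre product
\[
\cW\coloneqq\{(b,(v_\sigma)_{\sigma\in H\backslash\Gamma})\mid b\in\cB',\ v_\sigma\in\cV,\ p(v_\sigma)=\pi(\sigma b)\}.
\]
It is smooth and projective over $\cB'$ with connected fibres, so it is a family over $T$. The group $\Gamma$ acts on it by $g(b,(v_\sigma))=(gb,(v_{\sigma g}))$.

The generic fibre of $W_t\to B'_t$ is the product of the base changes of $V$ along all $K_0$-embeddings $K\hookrightarrow\C(B'_t)$. The action of $\Gamma$ on this product is the descent datum which defines $R_{K/K_0}V$. So $W_t/\Gamma$ has the required function field, and we apply Lemma \ref{lem-quotient}.
\end{proof}

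\section{Deformations of Rational Varieties}

In this section we prove Theorem \ref{thm-intro}.

\subsection{A Brauer Class Vanishing on a Dense Set}\label{section-Brauer}
Let $E$ be a complex elliptic curve with a class $h\in H^1(E)$ of order $m$. Let $\cE\to T$ be a non-isotrivial elliptic scheme with a class $h'\in H^1(\cE)$ whose restriction $h'_t$ to each fibre has order $m$. We write
\[
\cS\coloneqq E\times\cE,\qquad\gamma_t\coloneqq h\cup h'_t\in H^2(S_t),
\]
and
\[
\Sigma\coloneqq\{t\in T(\C)\mid\gamma_t=0\text{ in }H^2(\C(S_t))\}.
\]

\begin{lem}\label{lem-dense}
The set $\Sigma$ is countable and Euclidean dense in $T(\C)$.
\end{lem}

\begin{proof}
Write $E=\C/\Lambda$. Poincar\'e duality identifies $H^1(E,\Z)$ with $\Lambda$, and hence the middle K\"unneth component of $H^2(S_t,\Z)$ with $\Hom(H_1(E_t,\Z),\Lambda)$. The N\'eron--Severi group is the direct sum of the two outer components and of the subgroup $\Hom(E_t,E)$ of the middle one. So $t\in\Sigma$ if and only if $\gamma_t$ is the reduction modulo $m$ of a homomorphism $E_t\to E$. This forces $E_t$ to be isogenous to $E$, and $\Sigma$ is countable.

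Let $\lambda\in\Lambda$ be a lift of $h$. Over a small disc in $T$, choose an oriented basis $e_1,e_2$ of $H_1(E_t,\Z)$ with $h'_t(e_1)=1$ and $h'_t(e_2)=0$. Then $\gamma_t$ sends $e_1$ to $\lambda$ and $e_2$ to $0$ modulo $m$. In this basis $E_t=\C/(\Z+\Z\tau(t))$, where $\tau$ is holomorphic and nonconstant, hence open. Suppose that
\[
\tau(t)=\frac{m\mu}{(1+ml)\lambda}\qquad\text{with }\mu\in\Lambda,\ l\in\Z_{\geq0}.
\]
Multiplication by $(1+ml)\lambda$ then defines a homomorphism $E_t\to E$ which reduces to $\gamma_t$. Numbers of this form are dense in $\C$, so $\Sigma$ meets the disc.
\end{proof}

\subsection{A Fibration with an Unramified Class}\label{section-fibration}
We now fix the data. Let $Y$ be a smooth projective complex variety, defined over a countable algebraically closed field $k_0\subset\C$.
\begin{itemize}
\item Let $T$ be the modular curve $Y_1(2m)$. Let $\cE$ be the quotient of the universal elliptic curve by a section of exact order $m$, and let $h'$ be the class of the quotient map, viewed as an $M$-torsor. These are defined over $\overline\Q$.
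\item Choose $(E,h)$ with $j(E)\notin k_0$, and put $k\coloneqq\overline{k_0(j(E))}$.
\item Choose $s_1,s_2\in\C$ algebraically independent over $k$.
\end{itemize}
For $t\in T(\C)$, let $k_t\subset\C$ be the algebraic closure of the field generated by $t$ over $k$. Its transcendence degree over $k$ is at most one. Hence for every $t$ at least one of $s_1,s_2$ lies outside $k_t$. This is the reason for using two parameters.

Consider the smooth affine variety
\[
U\coloneqq\{(y_1,x_1,y_2,x_2)\in(\GL_m\times\mathbb G_m)^2\mid\det y_i=f_{s_i}(x_i)\text{ for }i=1,2\}.
\]
It is the product of $\SL_m^2$ and an open subset of $\A^2$, so it is rational. Let $G\coloneqq M^2$ act on $m\times m$ matrices through conjugation by the cyclic permutation matrix and by $\mathrm{diag}(1,\zeta,\dots,\zeta^{m-1})$, where $\zeta$ is the chosen root of unity. This gives an action on $U$. Choose an equivariant smooth projective compactification $\overline U$.

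The pair $(h,h')$ defines a $G$-torsor $\widetilde\cS\to\cS$, and we put
\[
\cV\coloneqq(\widetilde\cS\times\overline U)/G.
\]
This is smooth and projective over $\cS$, with fibres $\overline U$. Over $\C(S_t)$, the twist of the matrix algebra by the torsor is a cyclic algebra $A_t$ of class $\pm\gamma_t$; see \cite[\S2.5, \S4.7]{GS06}. So the generic fibre of $V_t\to S_t$ contains, as a dense open subset, the variety
\begin{equation}\label{equ-Nrd}
\Nrd(y_i)=f_{s_i}(x_i),\qquad y_i\in\GL_1(A_t),\quad x_i\in\mathbb G_m,\quad i=1,2.
\end{equation}
If $t\in\Sigma$, then $A_t$ is split and this variety is rational over $\C(S_t)$.

The points of $U$ at which both $y_i$ are scalar matrices are fixed by $G$. They form the product of dense open subsets $C_i^\circ\subset C_{s_i}$. We thus have an embedding
\begin{equation}\label{equ-embedding}
S_t\times C_1^\circ\times C_2^\circ\hookrightarrow V_t.
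\end{equation}
A complex point of $C_1^\circ\times C_2^\circ$ gives a section $o$ of $V_t\to S_t$.

\begin{lem}\label{lem-unramified}
For every $t$ and $i=1,2$, the class $\alpha_i\coloneqq\gamma_t\cup(x_i)$ lies in $H^3_{\nr}(V_t)$. It vanishes on the section $o$.
\end{lem}

\begin{proof}
Put $L\coloneqq\C(V_t)$. The element $y_i\in A_t\otimes L$ has distinct eigenvalues, since this holds at a general point of $U$. So $L[y_i]$ is an \'etale subalgebra of degree $m$. It splits $A_t$, and the reduced norm restricts to its norm. By \eqref{equ-Nrd} and the projection formula,
\begin{equation}\label{equ-relation}
\gamma_t\cup(f_{s_i}(x_i))=0\quad\text{in }H^3(L).
\end{equation}

Let $\nu$ be a discrete valuation of $L$ trivial on $\C$. As $S_t$ is proper, $\gamma_t$ comes from the valuation ring. Thus $\partial_\nu\alpha_i=\pm\nu(x_i)\bar\gamma_t$ by \eqref{equ-residue}, and we may assume that $\nu(x_i)\neq0$. In this case $\nu(f_{s_i}(x_i))=-|\nu(x_i)|$. The residue of \eqref{equ-relation} then gives $\nu(x_i)\bar\gamma_t=0$.

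Finally, $x_i$ is a nonzero complex constant on $o$, and hence an $m$-th power there.
\end{proof}

\begin{prop}\label{prop-nonzero}
Let $t\in T(\C)$, and choose $i$ with $s_i\notin k_t$.
\begin{itemize}
\item[(a)] If $t\notin\Sigma$, then $\alpha_i$ is nonzero in $H^3_{\nr}(Y\times V_t)$.
\item[(b)] If $t\notin T(k)$, then $u\mapsto u\cup\alpha_i$ is an injection $H^j_{\nr}(Y)\to H^{j+3}_{\nr}(Y\times V_t)$ for all $j$.
\end{itemize}
\end{prop}

\begin{proof}
Let $u\in H^j_{\nr}(Y)$ with $u\cup\alpha_i=0$. By Proposition \ref{prop-basic}(c), the class $u$ is defined over $k_0$. Using \eqref{equ-embedding} and a complex point of the other curve, we evaluate $u\cup\alpha_i$ at the generic point of $Y\times S_t\times C_i^\circ$. This gives
\[
u\cup\gamma_t\cup h_{s_i}=0\quad\text{in }H^{j+3}(\C(Y\times S_t\times C_{s_i})).
\]
By Proposition \ref{prop-basic}(c), the same equality holds over $\overline{k_t(s_i)}$. Lemmas \ref{lem-product} and \ref{lem-generic}(a) now show that
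\begin{equation}\label{equ-peeled}
u\cup h\cup h'_t=0\quad\text{in }H^{j+2}(k_t(Y\times S_t)).
\end{equation}

For (a), take $u=1$. Evaluating \eqref{equ-peeled} at a closed point of $Y$ gives $t\in\Sigma$.

For (b), we have $j(E_t)\notin k$ and $k_t=\overline{k(j(E_t))}$. By Lemma \ref{lem-generic}(b), the class $h'_t$ is generic over $k$ and the class $h$ is generic over $k_0$. Applying Lemma \ref{lem-product} twice to \eqref{equ-peeled}, we get $u=0$.
\end{proof}

\subsection{The Main Theorem}

\begin{thm}\label{thm-main}
With the data of Section \ref{section-fibration}, there is a family $\cX\to T$ of rationally connected varieties such that:
\begin{itemize}
\item[(i)] $X_t$ is rational for every $t$ in the countable dense set $\Sigma$;
\item[(ii)] $H^3_{\nr}(X_t)\neq0$ for every $t\notin\Sigma$;
\item[(iii)] for $t$ outside the countable set $T(k)$, the group $H^j_{\nr}(Y)$ embeds in $H^{j+3}_{\nr}(X_t)$ for all $j\geq0$.
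\end{itemize}
\end{thm}

\begin{proof}
Let $\cX$ be the family which Proposition \ref{prop-Weil family} attaches to $Y\times\cV\to Y\times\cS$. Fix $t$, and let $K_0$, $K$ and $V$ be as in that proposition. Then $K(V)=\C(Y\times V_t)$, and $o$ defines a point of $V(K)$.

If $t\in\Sigma$, then $V$ is rational over $K$. By Proposition \ref{prop-Weil}(a), the field $\C(X_t)$ is purely transcendental over $K_0$, and hence over $\C$. With Lemma \ref{lem-dense}, this proves (i). It follows that all fibres are rationally connected, since this property is invariant under smooth projective deformation \cite{KMM92}.

By Lemma \ref{lem-unramified}, the classes $u\cup\alpha_i$ lie in $H^*_{\nr}(K(V)/\C)$ and vanish at $o$. So (ii) and (iii) follow from Propositions \ref{prop-nonzero} and \ref{prop-Weil}(b).
\end{proof}

\begin{cor}\label{cor-main}
Let $N\geq3$. For a suitable $Y$, the family of Theorem \ref{thm-main} has the following properties.
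\begin{itemize}
\item[(i)] The conditions `$t\in\Sigma$', `$X_t$ is rational', `$X_t$ is stably rational' and `$Z^4(X_t)=0$' are equivalent.
\item[(ii)] For very general $t$, the group $H^n_{\nr}(X_t)$ has an element of order $m$ for $3\leq n\leq N$, and is infinite for $6\leq n\leq N$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) holds for any $Y$. Each condition implies the next, by Theorem \ref{thm-main}(i) and the isomorphism $Z^4(X_t)\cong H^3_{\nr}(X_t,\Q/\Z)$. The last implies the first by Theorem \ref{thm-main}(ii) and Proposition \ref{prop-CTV}.

For (ii), let $Y_0$ be a very general principally polarized abelian threefold. Totaro \cite{Tot16} proved that $\CH^2(Y_0)/\ell$ is infinite for every prime $\ell$. Hence $\CH^2(Y_0)/m$ is infinite, and so is $H^3_{\nr}(Y_0)$ by \eqref{equ-KZ}. Let $Y$ be the product of $Y_0$ with $N$ elliptic curves whose $j$-invariants are algebraically independent over a countable field of definition of $Y_0$. By Proposition \ref{prop-basic}(c) and Lemmas \ref{lem-product} and \ref{lem-generic}(b), the group $H^r_{\nr}(Y_0)$ embeds in $H^{r+l}_{\nr}(Y)$ for $0\leq l\leq N$. We take $r=0$ and $r=3$, and apply Theorem \ref{thm-main}(iii).
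\end{proof}

\begin{rem}
By \eqref{equ-KZ}, the higher cycle class map $\CH^{n-1}(X_t,n-3;M)\to H^{n+1}(X_t)$ is injective for $t\in\Sigma$, while for $6\leq n\leq N$ and very general $t$ its kernel is infinite. Also, by restriction and corestriction, the degree of any generically finite dominant rational map from a projective space to a very general $X_t$ is divisible by $m$.
\end{rem}

\section{Explicit Sixfolds and Fourfolds}

In this section $m=2$, and we prove Theorem \ref{thm-intro small}. The Brauer class now descends to a Kummer surface, which allows us to avoid the Weil restriction.

Let $T\coloneqq\A^1\setminus\{0,\pm1\}$, and recall that $p_t(b)=b(b-1)(b-t^2)$ and $d=p_2(a)p_t(b)$. Let $E_t$ be the elliptic curve with function field $\C(b,\sqrt{p_t(b)})$, and let $E\coloneqq E_2$, with coordinate $a$. Adjoining $r=\sqrt b$ gives a connected \'etale double cover $\widetilde E_t\to E_t$, where $\widetilde E_t$ is the smooth projective model of
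\[
w^2=(r^2-1)(r^2-t^2).
\]
These curves form families $\widetilde\cE\to\cE$ over $T$. We are in the situation of Section \ref{section-Brauer}, with $h=(a)$ and $h'=(b)$. Let $\Sigma$ be the resulting dense set.

\subsection{The Families}

\begin{lem}\label{lem-models}
For each of the equations \eqref{equ-six} and \eqref{equ-four}, there is a family $\cX\to T$ which contains the part $\{d\neq0\}$ of the hypersurface as an open subscheme over $T$. Its fibres are unirational.
\end{lem}

\begin{proof}
The group $G\coloneqq(\Z/2)^4$ acts on $\widetilde E_2\times\widetilde\cE$ by changing the signs of the coordinates $r_1,w_1,r_2,w_2$. We have $a=r_1^2$, $b=r_2^2$ and $d=(r_1w_1r_2w_2)^2$. On the open set where these coordinates are finite and nonzero, the action is free, with quotient $\{d\neq0\}\subset\A^2\times T$.

Let $U\subset\A^5$ be the smooth hypersurface
\[
y_0^2-z_1^2-z_2^2+z_3^2=1-\xi^4.
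\]
Let $G$ fix $y_0$ and multiply $z_1,z_2,z_3,\xi$ by the same signs as $r_1,r_2,r_1r_2,r_1w_1r_2w_2$. Choose an equivariant smooth projective compactification $\overline U$, and apply Lemma \ref{lem-quotient} to $\widetilde E_2\times\widetilde\cE\times\overline U$. Together with $a$, $b$ and $y_0$, the invariant functions
\[
y_1=\frac{z_1}{r_1},\qquad y_2=\frac{z_2}{r_2},\qquad y_3=\frac{z_3}{r_1r_2},\qquad x=\frac{\xi}{r_1w_1r_2w_2}
\]
identify a smooth open subset of the quotient with the part $\{d\neq0\}$ of \eqref{equ-six}. For \eqref{equ-four} we omit $z_2$ and $z_3$. Both hypersurfaces become rational after adjoining $\sqrt a$, since the equation is then linear in $y_0+\sqrt a\,y_1$.
\end{proof}

From now on $\cX$ is either of these two families.

\subsection{The Unramified Class}

\begin{lem}\label{lem-Kummer}
Let $F\supset\C$ be complete for a discrete valuation $\nu$ trivial on $\C$. Let $t\in F$ be a unit, and let $a,b\in F$ be such that $d=p_2(a)p_t(b)$ is a nonzero square. Then $\partial_\nu(a,b)=0$.
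\end{lem}

\begin{proof}
Write $\sim$ for equality modulo squares. If $\nu(b)\neq0$, then $p_t(b)\sim b$. If $b$ is a unit with reduction $1$ or $\bar t^{\,2}$, then $b\sim1$. In the remaining case $b$ and $p_t(b)$ are units. It follows that $\nu(b)$ is even when $\nu(p_t(b))$ is even, and that $b\sim1$ or $b\sim p_t(b)$ when $\nu(p_t(b))$ is odd. The same holds for $a$ and $p_2(a)$.

By assumption $p_2(a)\sim p_t(b)\eqqcolon p$. If $\nu(p)$ is even, then $\nu(a)$ and $\nu(b)$ are even, and the residue vanishes. If $\nu(p)$ is odd, then each of $a,b$ is equivalent to $1$ or $p$, and so $(a,b)=0$.
\end{proof}

\begin{prop}\label{prop-alpha}
The symbol $\alpha\coloneqq(a,b,1-dx^2)$ lies in $H^3_{\nr}(\cX)$.
\end{prop}

\begin{proof}
We use two identities in $H^3(\C(\cX))$. First,
\[
(b,p_t(b))=(b,b)+(b,1-b)+(b/t^2,1-b/t^2)=0,
\]
and likewise $(a,p_2(a))=0$. Hence $(a,b,d)=0$. Second, $1-d^2x^4$ is a reduced norm of the quaternion algebra $(a,b)$, by the equation of $\cX$. Hence $(a,b,1-d^2x^4)=0$, that is,
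\[
\alpha=(a,b,1+dx^2).
\]

Let $\nu$ be the valuation of a prime divisor of $\cX$, with completion $F$ and residue field $\kappa$. Note that $t$ is a unit. If $\nu(dx^2)>0$, then $1-dx^2$ is a square in $F$. If $\nu(dx^2)<0$, then $1-dx^2$ is $d$ times a square. In both cases $\alpha$ vanishes over $F$.

Suppose that $\nu(dx^2)=0$. Choose $e\in\{dx^2,-dx^2\}$ such that $1-e$ is a unit. Then $\alpha=(a,b,1-e)$, and
\[
\partial_\nu\alpha=\partial_\nu(a,b)\cup(1-\bar e).
\]
The extension $F(\sqrt d)=F(\sqrt e)$ is unramified, with residue field $\kappa(\sqrt{\bar e})$. By Lemma \ref{lem-Kummer}, the class $\partial_\nu(a,b)\in H^1(\kappa)$ dies in this field, so it equals $0$ or $(\bar e)$. Thus $\partial_\nu\alpha=0$ by the Steinberg relation.
\end{proof}

The functions $a$, $b$ and $1-dx^2$ are units at the generic point of every fibre. So the restriction $\alpha_t\in H^3_{\nr}(X_t)$ is given by the same symbol.

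\subsection{Special and Transcendental Fibres}

\begin{thm}\label{thm-small}
There is a class $c\in H^4(\cX,\Z)$ such that $2c$ is algebraic and:
\begin{itemize}
\item[(i)] for $t\in\Sigma$, the class $c_t$ is algebraic, and in the case of \eqref{equ-six} the variety $X_t$ is rational;
\item[(ii)] for transcendental $t$, the class $c_t$ is not algebraic and $H^3_{\nr}(X_t,\Z/2)\neq0$.
\end{itemize}
\end{thm}

\begin{proof}
Let $c$ be a lift of $\beta(\alpha)$. By Proposition \ref{prop-CTV}, the class $2c$ is algebraic, and $c_t$ is algebraic if and only if $\alpha_t=0$.

(i) The field $K\coloneqq\C(a,b,\sqrt d)$ is the function field of the Kummer surface of $E\times E_t$. By Lemma \ref{lem-Kummer}, the class $(a,b)_K$ belongs to the Brauer group of this surface. Over $\C$, the pull-back from the Brauer group of a Kummer surface to that of the abelian surface is an isomorphism \cite[Proposition 1.3]{SZ12}. Since $t\in\Sigma$, we get $(a,b)_K=0$.

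The quadratic extension $K(x)$ of $\C(a,b,x)$ therefore embeds in the quaternion algebra $(a,b)$. The elements $1-dx^2$ and $1+dx^2$ are the norms of $1+x\sqrt d$ and $1+x\sqrt{-d}$, so both are reduced norms. It follows that $\alpha_t=0$. Their product is a reduced norm as well. This says that the smooth quadric \eqref{equ-six} over $\C(a,b,x)$ has a rational point, so it is rational.

(ii) Let $C$ be the smooth projective model of $z^2=1-\xi^4$. The formulas
\[
x=\xi/\sqrt d,\qquad y_0=z,\qquad y_i=0\ \text{ for }i>0
\]
define a point of $X_t$ over $\C(E\times E_t\times C)$. The value of $\alpha_t$ at this point is $(a,b,1-\xi^2)$, and it suffices to show that this symbol is nonzero.

The function $1-\xi^2$ has an even divisor on $C$. It is not a square on $C$, because neither $1-\xi^2$ nor $1+\xi^2$ is a square in $\C(\xi)$. So it defines a nonzero class in $H^1(C)$. The curve $C$ has complex multiplication, given by $\xi\mapsto\sqrt{-1}\,\xi$. The curve $E$ does not, as $j(E)=2^4\cdot13^3/9$ is not an integer. Hence $E$ and $C$ are not isogenous, and no nonzero element of $H^1(E)\otimes H^1(C)$ is the class of a divisor. Therefore
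\[
(a,1-\xi^2)\neq0\quad\text{in }H^2(\overline\Q(E\times C)).
\]
Since $t$ is transcendental, the class $(b)\in H^1(E_t)$ is generic over $\overline\Q$ by Lemma \ref{lem-generic}(b). We conclude by Lemma \ref{lem-product} and Proposition \ref{prop-basic}(c).
\end{proof}

\begin{rem}
For the fourfolds \eqref{equ-four} and $t\in\Sigma$, we have shown that $c_t$ is algebraic, but not that the whole group $Z^4(X_t)$ vanishes. We do not know whether a deformation of a rational fourfold or fivefold can violate the integral Hodge conjecture in degree four.
\end{rem}

\end{document}
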